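\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\swapnumbers
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fm}{\mathfrak m}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\Gam}{\Gamma}
\newcommand{\Gab}{\Gamma^{\rm ab}}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\del}{\delta}
\newcommand{\om}{\omega}
\newcommand{\sig}{\sigma}
\newcommand{\te}{\theta}
\newcommand{\vt}{\vartheta}
\newcommand{\vf}{\varphi}
\newcommand{\vs}{\varsigma}
\newcommand{\ve}{\varepsilon}
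\newcommand{\wa}{\mathsf a}
\newcommand{\wb}{\mathsf b}
\newcommand{\wc}{\mathsf c}
\newcommand{\one}{\mathbf 1}

\begin{document}
\title[Closed orbits in nilpotent covers]{Closed orbits and mixing in nilpotent covers\\ via iterated integrals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}\noindent
We consider a hyperbolic flow, for instance the geodesic flow of a closed manifold of variable negative curvature, and a regular cover with a nilpotent deck group $\Gam$. Under the assumptions which are customary for abelian covers we prove a Chebotarev type theorem. For every conjugacy class $\al\subset\Gam$, the number of prime closed orbits with period at most $T$ and Frobenius class $\al$ is asymptotic to $C_\al e^{hT}T^{-1-(D-d)/2}(\log T)^k$. Here $D$ is the growth degree of $\Gam$, and $\al$ has of order $a^d(\log a)^k$ elements of length at most $a$. We also show that the lifted flow is mixing after normalization by $T^{D/2}$, for every centered equilibrium state. First, we write the holonomy in terms of iterated integrals and obtain its scaling limit from the rough invariance principle. Then we turn this into a local limit theorem by means of an energy inequality for transfer operators.
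\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}\label{sec1}

Since the work of Margulis \cite{Ma} it has been known that a weakly mixing Anosov flow with entropy $h$ has asymptotically $e^{hT}/hT$ prime closed orbits of period at most $T$. Given a regular cover with deck group $\Gam$, each closed orbit $\gamma$ has, besides its period $\ell(\gamma)$, a Frobenius conjugacy class $\langle\gamma\rangle\subset\Gam$. The dynamical Chebotarev problem asks for the asymptotics of
\begin{equation}\label{1.1}
\pi(T,\al)=\#\{\gamma\text{ prime}:\ \ell(\gamma)\le T,\ \langle\gamma\rangle=\al\}.
\end{equation}
For finite $\Gam$ the answer is the same as in number theory (see \cite{PP}). For abelian $\Gam$ of rank $b$ it was shown in \cite{PS}, \cite{La1}, \cite{KS}, \cite{Po}, \cite{Sh} and \cite{BL}, in increasing generality, that
\begin{equation}\label{1.2}
\pi(T,\al)\sim C_\al\,e^{hT}\,T^{-1-b/2},
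\end{equation}
where for nonreversible flows $h$ may be smaller than the topological entropy. The companion result, that correlations of the lifted flow decay as $T^{-b/2}$, can be found in \cite{OP} and \cite{DNP}. All these papers decompose the problem along the characters of $\Gam$.

Nilpotent groups form the next case, and by Gromov's theorem they exhaust, up to finite index, the covers of polynomial growth. Here characters see only the abelianization, and the unitary dual of $\Gam$ has in general no usable description. Dougall and Sharp \cite{DS} found the exponential growth rate of closed orbits for all amenable covers. Katsuda \cite{Ka} developed a Floquet--Bloch theory for torsion free nilpotent groups. He applied it to closed geodesics with a central Frobenius class on compact hyperbolic surfaces, where it also gives asymptotic expansions, and he raised the problem of treating general hyperbolic flows. Local limit theorems on nilpotent groups are known for products of independent elements (see \cite{Al}, \cite{Ho} and \cite{BB}), but the holonomy and the period of an orbit are not built from independent steps.

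In this paper we find the asymptotics of (\ref{1.1}) for all hyperbolic flows, all nilpotent covers and all conjugacy classes, assuming only the conditions on the abelianized cover under which (\ref{1.2}) is proved. We obtain the corresponding mixing theorem as well. To our knowledge, neither result was known for general Anosov flows even when $\Gam$ is the Heisenberg group. Noncentral classes show an effect with no abelian counterpart: the power of $T$ need not be an integer or a half integer.

We start from the idea used by Friz and Kifer \cite{FK} for diffusion approximation in averaging. They approximate a weakly dependent process, together with its iterated integrals of second order, by a Brownian rough path with a deterministic correction. Everything else, including iterated integrals of higher orders, then follows by pathwise continuity (for weak convergence this approach goes back to \cite{KM}). In a nilpotent group the holonomy of an orbit is a fixed polynomial in finitely many iterated integrals. This gives its scaling limit, a hypoelliptic diffusion in which the correction appears as a drift along commutators. For random walks the link between rough paths and nilpotent groups was used in \cite{BFH} and \cite{IKN}.

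An invariance principle does not see individual elements of $\Gam$, and the main new step is a regularity estimate which closes this gap. We let the transfer operator act on $\ell^2(\Gam)$-valued functions, as Stadlbauer \cite{St} did in his study of amenability. We then construct an equivalent norm which decreases at each step at least by the Dirichlet energy on $\Gam$, in the spirit of the modified norms of \cite{Vi}. This makes the method of Nash \cite{Na} available and gives pointwise and gradient bounds of the kind known for random walks \cite{HS}. The passage from a central limit theorem and equicontinuity to a local limit theorem is as in \cite{BH}, and the passage from a renewal theorem to closed orbits follows Lalley \cite{La2}.

Section \ref{sec2} contains the setup and the statements. In Section \ref{sec3} we identify the scaling limit, and in Section \ref{sec4} we prove the energy inequality and the regularity estimates. They are combined in Section \ref{sec5} into a renewal theorem, which is applied to mixing and closed orbits in Section \ref{sec6}.

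\section{Preliminaries and main results}\label{sec2}

\subsection{Nilpotent groups}
Let $\Gam$ be an infinite finitely generated nilpotent group with identity $1$, a finite symmetric generating set $S$ and word length $|g|$. We recall some standard facts from \cite{CG} and \cite{Br}. The torsion subgroup of $\Gam$ is finite, and the quotient by it is a cocompact lattice $\hat\Gam$ in a simply connected nilpotent Lie group $G$. We identify $G$ with its Lie algebra $\fg$ by the exponential map and write $\hat g\in\fg$ for the image of $g\in\Gam$.

Let $\fg=\fg_1\supset\dots\supset\fg_{\kappa+1}=0$ be the lower central series and choose $V_j$ with $\fg_j=V_j\oplus\fg_{j+1}$. For $z=\sum z_j$ with $z_j\in V_j$ set
\[
\del_az=\sum_ja^jz_j,\qquad \|z\|=\max_j|z_j|^{1/j},\qquad D=\sum_jj\dim V_j .
\]
As $a\to\infty$, the products $\del_{1/a}(\del_az\cdot\del_az')$ converge locally uniformly to the product of a graded group $G_\infty$ on the same space. Both $G$ and $G_\infty$ are generated by $V_1$. We have
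\begin{equation}\label{2.1}
1+|g|\asymp1+\|\hat g\|,\qquad \#\{g:|g|\le a\}\asymp a^D\quad(a\ge1),
\end{equation}
and we normalize the Lebesgue measure on $\fg$ so that
\begin{equation}\label{2.2}
\lim_{a\to\infty}a^{-D}\sum_{g\in\Gam}F(\del_{1/a}\hat g)=\int F(z)\,dz\quad\text{for }F\in C_c(\fg).
\end{equation}
The convergence of the products and (\ref{2.1}) have two consequences which we will use repeatedly. Suppose that $\del_{1/a}\hat g_a\to z$. Then the limit does not change if $\hat g_a$ is multiplied on either side by bounded elements of $G$. If also $\del_{1/a}\hat g'_a\to z$, then $|g_a^{-1}g_a'|=o(a)$.

Let $X_1,\dots,X_b$ be the left invariant vector fields on $G_\infty$ given by a basis of $V_1$. For a $b\times b$ matrix $\vs$ with nonnegative definite symmetric part, consider the diffusion started at $0$ with the generator
\begin{equation}\label{2.3}
\sum_{i,j}\vs_{ij}X_iX_j=\frac12\sum_{i,j}(\vs_{ij}+\vs_{ji})X_iX_j+\frac12\sum_{i,j}\vs_{ij}[X_i,X_j].
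\end{equation}
Its density at time $t$, when it exists, is denoted by $p_t$. It satisfies $p_t(z)=t^{-D/2}p_1(\del_{1/\sqrt t}z)$.

\subsection{Hyperbolic flows}
Let $\phi_t$ be a $C^2$ flow on a connected manifold $M$ and let $\Lambda$ be a basic hyperbolic set which is neither a point nor a single closed orbit (see \cite{BR}). For a transitive Anosov flow $\Lambda=M$. Let $\tilde M\to M$ be a regular cover with deck group $\Gam$, and let $\tilde\phi_t$ and $\tilde\Lambda$ be the lifts. For a closed orbit $\gamma\subset\Lambda$, the class $\langle\gamma\rangle$ consists of all $g$ such that $\tilde\phi_{\ell(\gamma)}\zeta=g\zeta$ for some $\zeta$ over $\gamma$. Its image in $\Gab=\Gam/[\Gam,\Gam]$ is denoted by $[\gamma]$. We will use the following conditions (cf.\ \cite{BL}).
\begin{itemize}
\item[(A)] The pairs $([\gamma],\ell(\gamma))$ generate a dense subgroup of $\Gab\times\R$.
\item[(B)] Every nonzero homomorphism $\om:\Gam\to\R$ is positive on some $\langle\gamma\rangle$.
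\end{itemize}
If (B) fails, then some classes contain no closed orbits at all.

Represent $\om\in\mathrm{Hom}(\Gam,\R)$ by a closed $1$-form depending linearly on $\om$, and let $F_\om$ be its value on the vector field of the flow. An invariant measure $\fm$ on $\Lambda$ is \emph{centered} if $\int F_\om d\fm=0$ for all $\om$. To each centered equilibrium state of a H\"older potential we attach the matrix $\vs$ given by the Green--Kubo type formula (\ref{3.2}) below. Under (A), the corresponding density $p_t$ exists and is continuous and strictly positive; this is a part of Theorem \ref{thm2.4}.

The pressure $h(\om)$ of $F_\om$ is a smooth convex function. It dominates each $\om(\langle\gamma\rangle)/\ell(\gamma)$, and so under (B) it attains its minimum $h$ at some $\om_*$. The derivative vanishes there, which means that the equilibrium state $\fm_*$ of $F_{\om_*}$ is centered. Hence $h$ is the entropy of $\fm_*$, and $h>0$.

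\begin{theorem}\label{thm2.1}
Assume (A) and (B), and let $p_t$ be the kernel attached to $\fm_*$. Then for every conjugacy class $\al\subset\Gam$, as $T\to\infty$,
\begin{equation}\label{2.4}
\pi(T,\al)\sim e^{-\om_*(\al)}\,\frac{e^{hT}}{hT}\,\sum_{g\in\al}p_T(\hat g).
\end{equation}
Moreover, there are a rational $d_\al\ge0$, an integer $k_\al\ge0$ and $C_\al>0$ such that $\#\{g\in\al:|g|\le a\}\asymp a^{d_\al}(\log a)^{k_\al}$ as $a\to\infty$, and
\begin{equation}\label{2.5}
\pi(T,\al)\sim C_\al\,\frac{e^{hT}(\log T)^{k_\al}}{T^{1+(D-d_\al)/2}}.
\end{equation}
\end{theorem}

Conditions (A) and (B) hold for every nilpotent cover if $\phi_t$ is a transitive Anosov flow which is homologically full, that is, has a closed orbit in each class of $H_1(M,\Z)$. This is clear for (B). To check (A), suppose that $\chi([\gamma])e^{i\te\ell(\gamma)}=1$ for all $\gamma$, where $\chi$ is a character of $\Gab$. Write $\chi^n=e^{i\om}$ for some $n\ge1$. The Liv\v sic theorem gives a continuous map from $M$ to the circle whose winding number along each $\gamma$ is $(\om(\langle\gamma\rangle)+n\te\ell(\gamma))/2\pi$. A null homologous orbit shows that $\te=0$, and then $\chi=1$.

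Geodesic flows of closed negatively curved manifolds are homologically full (see \cite{Sh}). Time reversal gives $h(\om)=h(-\om)$ for them, so we can take $\om_*=0$.

\begin{corollary}\label{cor2.2}
Let $V$ be a closed Riemannian manifold of negative curvature whose geodesic flow has topological entropy $h$, and let $\Gam$ be an infinite nilpotent quotient of $\pi_1(V)$. Then (\ref{2.5}) holds for oriented prime closed geodesics and every conjugacy class. In particular, for every central $g\in\Gam$,
\[
\pi(T,\{g\})\sim\frac{p_1(0)}h\,\frac{e^{hT}}{T^{1+D/2}}.
\]
\end{corollary}

The next result describes the correlations of the lifted flow.

\begin{theorem}\label{thm2.3}
Assume (A). Let $\fm$ be a centered equilibrium state of a H\"older potential, $\tilde\fm$ its $\Gam$-invariant lift and $p_t$ the attached kernel. Then for $f_1,f_2\in C_c(\tilde\Lambda)$, uniformly in $g\in\Gam$ as $T\to\infty$,
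\begin{equation}\label{2.6}
\int f_1(\zeta)f_2(g^{-1}\tilde\phi_T\zeta)\,d\tilde\fm(\zeta)=p_T(\hat g)\int f_1d\tilde\fm\int f_2d\tilde\fm+o(T^{-D/2}).
\end{equation}
In particular, $T^{D/2}\int f_1\cdot f_2\circ\tilde\phi_T\,d\tilde\fm\to p_1(0)\int f_1d\tilde\fm\int f_2d\tilde\fm$.
\end{theorem}

\subsection{Symbolic setup}\label{sub2.3}
By \cite{Bo} and \cite{BR} (see also \cite{PP}), the flow on $\Lambda$ is a bounded-to-one H\"older factor of a suspension over a mixing two sided subshift of finite type $(\Sigma^\pm,\sig)$. The pullback of the cover to the Cantor set $\Sigma^\pm$ is trivial. Hence the lifted flow is a factor of the translation flow in $u$ on the quotient of $\Sigma^\pm\times\Gam\times\R$ by the map
\begin{equation}\label{2.7}
\mathsf S(y,g,u)=(\sig y,\ g\psi(y),\ u-r(y)),
\end{equation}
where $\psi$ is locally constant and $r>0$ is H\"older. After recoding and adding a coboundary to $r$, we may assume that $\psi(y)=\psi(y_0,y_1)$ and that $r$ is a function on the one sided shift $\Sigma$. Put
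\[
\psi_n(y)=\psi(y)\psi(\sig y)\cdots\psi(\sig^{n-1}y),\qquad r_n(y)=\sum_{0\le i<n}r(\sig^iy).
\]
A point $y=\sig^ny$ codes a closed orbit, possibly a multiple one, of period $r_n(y)$ whose class contains $\psi_n(y)$. The closed orbits which meet the boundaries of the Markov sections lie in a proper closed invariant set $\Lambda'\subset\Lambda$. Every other closed orbit is coded exactly once and with the same least period.

An equilibrium state $\fm$ of a H\"older potential corresponds to $\bar r^{-1}\mu\times du$, where $\mu$ is a Gibbs measure and $\bar r=\int r\,d\mu$. It is centered if and only if
\begin{equation}\label{2.8}
\int\om\circ\psi\,d\mu=0\quad\text{for all }\om\in\mathrm{Hom}(\Gam,\R).
\end{equation}
There is a H\"older function $J>0$ on $\Sigma$ such that the operator $L\vf(x)=\sum_{\sig y=x}J(y)\vf(y)$ satisfies $L1=1$, preserves $\mu$, and $L^n\vf\to\int\vf\,d\mu$ uniformly for continuous $\vf$. Write $J_n=\prod_{0\le i<n}J\circ\sig^i$.

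For a function $f$ on $\Sigma$ with values in a normed space, set
\[
|f|_\vt=\sup\{\vt^{-j}\|f(x)-f(x')\|:\ j\ge1,\ x_i=x'_i\text{ for }0\le i<j\}.
\]
Fix $\vt\in(0,1)$ so that $|r|_\vt$ and $|\log J|_\vt$ are finite. Let $\wb$ be a word of length $n$ with cylinder $[\wb]$, let $\wb x\in\Sigma$, and let $x,x'$ agree in the first $j\ge1$ symbols. Then
\begin{equation}\label{2.9}
\begin{gathered}
|\log J_n(\wb x)-\log J_n(\wb x')|+|r_n(\wb x)-r_n(\wb x')|\le C\vt^j,\\
\psi_n(\wb x)=\psi_n(\wb x'),\qquad J_n(\wb x)\le C\mu[\wb].
\end{gathered}
\end{equation}
Here and below $C$ and $c$ are positive constants which may change from line to line.

Theorems \ref{thm2.1} and \ref{thm2.3} will be derived from the following renewal theorem. For a locally constant $\vf:\Sigma\to\R$ and a compactly supported Riemann integrable $\be:\R\to\R$ define
\[
U(x,g,T)=\sum_{n\ge0}\ \sum_{\sig^ny=x,\ \psi_n(y)=g}J_n(y)\vf(y)\be(r_n(y)-T).
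\]

\begin{theorem}\label{thm2.4}
Assume (A) and (\ref{2.8}). Then $p_1$ exists, is continuous and satisfies $0<p_1(z)\le Ce^{-c\|z\|}$. Uniformly in $x\in\Sigma$ and $g\in\Gam$, as $T\to\infty$,
\begin{gather}
U(x,g,T)=\frac{p_T(\hat g)}{\bar r}\int\vf\,d\mu\int\be\,du+o(T^{-D/2}),\label{2.10}\\
|U(x,g,T)|\le CT^{-D/2}\exp\big(-c(|g|/\sqrt T)^{1/2}\big).\label{2.11}
\end{gather}
\end{theorem}

\begin{remark}
Let $\Gam=\Z^3\rtimes\Z$, where the generator of $\Z$ acts by $e_1\mapsto e_1+e_2$, $e_2\mapsto e_2+e_3$, $e_3\mapsto e_3$. This group has two generators, so it is a quotient of the fundamental group of any closed orientable surface of genus at least two. Here $D=7$. The class of $e_1$ is $\{e_1+ne_2+\binom n2e_3:\,n\in\Z\}$, and its $n$th element has length of order $|n|^{2/3}$. Thus $d_\al=3/2$, $k_\al=0$ and $\pi(T,\al)\sim C_\al e^{hT}T^{-15/4}$.
\end{remark}

\begin{remark}
We obtain only the leading terms. The constants in Section \ref{sec4} depend on a bound for the frequency dual to $r$, and the qualitative condition (A) gives no control of this dependence.
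\end{remark}

From now on we assume (A) and (\ref{2.8}).

\section{Invariance principle for nilpotent products}\label{sec3}

\subsection{Iterated integrals}
Since $V_1$ generates $G$, each of the finitely many values of $\hat\psi$ is a product $v_1\cdots v_l$ of elements of $V_1$, with a common $l$. Fix such factorizations. If $v_1\cdots v_l$ is the one for $\hat\psi(\sig^ny)$, set
\[
\xi(t,y)=\big(r(\sig^ny)-\bar r,\ lv_i\big)\in\R\times V_1\quad\text{for }n+\tfrac{i-1}l\le t<n+\tfrac il .
\]
We number the coordinates of $\xi$ by $0,1,\dots,b$. The vectors $\eta(n)=\int_n^{n+1}\xi(t)dt$ have mean zero by (\ref{2.8}), because $v_1+\dots+v_l$ is the $V_1$ component of $v_1\cdots v_l$. Put
\begin{equation}\label{3.1}
\mathsf G_{ij}=\sum_{n\ge1}\int\eta_i(0)\eta_j(n)\,d\mu+\int\Big(\int_{0<u<t<1}\xi_i(u)\xi_j(t)\,du\,dt\Big)d\mu
\end{equation}
and
\begin{equation}\label{3.2}
\vs_{ij}=\mathsf G_{ij}/\bar r,\qquad 1\le i,j\le b.
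\end{equation}
The process $\xi$ is a bounded suspension process with roof $1$ over the exponentially $\phi$-mixing system $(\Sigma^\pm,\mu)$, and it depends on distant coordinates exponentially weakly. So the following special case of \cite[Theorem 2.5 and Section 7.3]{FK} applies.

\begin{theorem}\label{thm3.1}
The process $\xi$ can be realized on one space with a Brownian motion $W$ of covariance $\mathsf G+\mathsf G^{\top}$ so that the following holds. For every $j\ge1$ there is $\ve>0$ such that almost surely
\[
\sup_{0\le t\le1}\Big|N^{-j/2}\int_{0<t_1<\dots<t_j<Nt}\xi(t_1)\otimes\dots\otimes\xi(t_j)\,dt_1\cdots dt_j-\mathbf W^j_N(t)\Big|=O(N^{-\ve}).
\]
Here $W_N(t)=N^{-1/2}W(Nt)$, and $\mathbf W_N=(1,\mathbf W_N^1,\mathbf W_N^2,\dots)$ solves the It\^o equation $d\mathbf W_N=\mathbf W_N\otimes dW_N+\mathbf W_N\otimes\mathsf G\,dt$ with $\mathbf W_N(0)=1$.
\end{theorem}

We will use only the resulting convergence in law.

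\begin{lemma}\label{lem3.2}
Under $\mu$ the variables $N^{-1/2}\max_{n\le N}(|\psi_n|+|r_n-n\bar r|)$ are tight. The pairs
\[
Z_N=\big(\del_{1/\sqrt N}\hat\psi_N,\ N^{-1/2}(r_N-N\bar r)\big)
\]
converge in law to a limit $Z$ whose first component is distributed as the diffusion (\ref{2.3}) at time $\bar r$. Moreover, $\int\vf F(Z_N)d\mu\to EF(Z)\int\vf\,d\mu$ for continuous $\vf$ on $\Sigma$ and bounded continuous $F$.
\end{lemma}
\begin{proof}
Disregard for a moment the coordinate $0$. The iterated integrals over $[0,n]$ up to order $\kappa$ form an element of the free nilpotent group of step $\kappa$ over $V_1$. By Chen's relation it is the product of the exponentials of the successive linear pieces of the path. Let $\Pi$ be the homomorphism from this group to $G$ which is the identity on $V_1$. Then $\Pi$ maps this element to $\hat\psi_n$.

In exponential coordinates $\Pi$ is linear and sends brackets of degree $j$ into $\fg_j$. Hence $\del_{1/a}\Pi\del_a$ converges, as $a\to\infty$, to a homomorphism $\Pi_\infty$ into $G_\infty$. By Theorem \ref{thm3.1}, the processes $\del_{1/\sqrt N}\hat\psi_{[Nt]}$ converge in law in the uniform norm to $\Pi_\infty\mathbf W_1(t)$, jointly with the normalized sums of $r-\bar r$.

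In Stratonovich form the equation for $\mathbf W_1$ has the drift $\frac12(\mathsf G-\mathsf G^\top)$, which $\Pi_\infty$ sends to $\frac12\sum\mathsf G_{ij}[X_i,X_j]$. So the limit has the generator $\bar r\sum\vs_{ij}X_iX_j$. Together with (\ref{2.1}) this proves the first two claims.

For fixed $j$ we have $\psi_N\circ\sig^j=\psi_j^{-1}\psi_N\cdot\psi_j\circ\sig^N$, and so $Z_N\circ\sig^j-Z_N\to0$ in probability. Also $\int\vf F(Z_N\circ\sig^j)d\mu=\int L^j\vf\,F(Z_N)d\mu$. Letting $N\to\infty$ and then $j\to\infty$ gives the last claim.
\end{proof}

\subsection{A lazy chain}
Condition (A) does not exclude periodicity in the number of symbols. To remove it we use a lazy Markov chain $(Y_m,\Psi_m,R_m)$ on $\Sigma\times\Gam\times\R$, which under $P_x$ starts from $(x,1,0)$. At each step it stays in place with probability $1/2$, and for each $y\in\sig^{-1}Y_m$ it moves to $(y,\psi(y)\Psi_m,r(y)+R_m)$ with probability $J(y)/2$. Set
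\[
K_m(x,g,T)=E_x\big(\vf(Y_m)\be(R_m-T);\ \Psi_m=g\big).
\]
Since $\sum_m2^{-m}\binom mn=2$ for every $n$,
\begin{equation}\label{3.3}
U(x,g,T)=\frac12\sum_{m\ge0}K_m(x,g,T).
\end{equation}

Under $P_\mu=\int P_xd\mu(x)$, the state at time $m$ has the law of $(y,\psi_n(y),r_n(y))$, where $y$ has law $\mu$ and $n$ is an independent binomial variable with parameters $(m,1/2)$. Apply Lemma \ref{lem3.2} and the central limit theorem for $n$. We obtain a probability measure $\lambda$ on $\fg\times\R$ such that, for bounded continuous $F$,
\begin{equation}\label{3.4}
E_\mu\Big(\vf(Y_m)F\Big(\del_{1/\sqrt m}\hat\Psi_m,\frac{R_m-m\bar r/2}{\sqrt m}\Big)\Big)\to\int\vf\,d\mu\int F\,d\lambda.
\end{equation}
The first marginal of $\lambda$ is the law of the diffusion (\ref{2.3}) at time $\bar r/2$.

\begin{lemma}\label{lem3.3}
Let $\mathsf d_j=|\Psi_j|+|R_j-j\bar r/2|$. For all $x\in\Sigma$, $m\ge1$ and $u\ge0$,
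\[
P_x\big(\max_{j\le m}\mathsf d_j>u\sqrt m\big)\le Ce^{-cu}.
\]
\end{lemma}
\begin{proof}
If the chain has made $n$ moves and reached $y$, then the earlier values of $(\Psi,R)$ are $(\psi_i(y)^{-1}\psi_n(y),\,r_n(y)-r_i(y))$ with $i\le n$. So $m^{-1/2}\max_{j\le m}\mathsf d_j$ is tight under $P_\mu$, by Lemma \ref{lem3.2} and Kolmogorov's inequality for the number of moves. By (\ref{2.9}), averaging over the starting points with the same first symbol as $x$,
\[
P_x(\max_{j\le m}\mathsf d_j>t)\le CP_\mu(\max_{j\le m}\mathsf d_j>t-C).
\]
Hence there is $A$ such that $P_x(\max_{j\le m}\mathsf d_j>A\sqrt m)\le1/2$ for all $x$ and $m$. The displacement $\mathsf d$ is subadditive along the chain, and one step contributes at most $C$. By the strong Markov property, the probability of exceeding $k(A\sqrt m+C)$ by time $m$ is at most $2^{-k}$.
\end{proof}

\section{Energy estimates for transfer operators}\label{sec4}

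\subsection{General lemmas}
Fix $\Theta\ge1$ and let $|\te|\le\Theta$. Constants in this section may depend on $\Theta$ but not on $\te$. Denote by $\one_g$ the indicator of $g\in\Gam$ and by $*$ the convolution on $\Gam$. The operators
\[
\rho(g,t)v=e^{i\te t}\,v*\one_g
\]
are isometries of $\ell^1(\Gam)$ and $\ell^2(\Gam)$, and $\rho(g',t')\rho(g,t)=\rho(gg',t+t')$. For $v\in\ell^2(\Gam)$ put
\[
\cE(v)=\max_{s\in S}\|v*\one_s-v\|_2+|\te|\,\|v\|_2 .
\]
By the triangle inequality,
\begin{equation}\label{4.1}
\|\rho(g,t)v-v\|_2\le(|g|+|t|)\cE(v).
\end{equation}
Comparing $v$ with the average of $v*\one_g$ over $|g|\le a$ and using (\ref{2.1}), we get $\|v\|_2\le a\cE(v)+Ca^{-D/2}\|v\|_1$ for all $a>0$. Optimizing in $a$ gives the Nash inequality
\begin{equation}\label{4.2}
\|v\|_2\le C\cE(v)^{D/(D+2)}\quad\text{whenever }\|v\|_1\le1.
\end{equation}

For $f:\Sigma\to\ell^i(\Gam)$, $i=1,2$, define
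\[
\cL f(x)=\sum_{\sig y=x}J(y)\rho(\psi(y),r(y))f(y),\qquad\cP=\tfrac12(I+\cL).
\]
Write $\|f\|_{(i)}=\|f\|_\infty+|f|_\vt$, where both terms are computed with the $\ell^i$ norm. Pairing the preimages of two points with the same first symbol, we obtain in both cases
\begin{equation}\label{4.3}
\|\cL f\|_\infty\le\|f\|_\infty,\qquad|\cL f|_\vt\le\vt|f|_\vt+C\|f\|_\infty.
\end{equation}
Thus the powers of $\cL$ are uniformly bounded in $\|\cdot\|_{(i)}$. Below, $\|f\|_\infty$, $|f|_\vt$ and $\|f\|_{L^2}=(\int\|f\|_2^2d\mu)^{1/2}$ always refer to $\ell^2$-valued functions.

Fix a periodic point $o=\wc\wc\wc\cdots$, where the word $\wc$ has length $l_0$. Call $(y,n)$ a \emph{loop} if $y_0=o_0$ and $\sig^ny=o$. For a loop set
\[
t_k(y,n)=r_{kl_0+n}(\wc^ky)-kr_{l_0}(o)=r_n(y)+\sum_{i=1}^k\big(r_{l_0}(\wc^iy)-r_{l_0}(o)\big).
\]
This sequence has a limit $t(y,n)$, and $|t_k(y,n)-t(y,n)|\le C\vt^k$.

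\begin{lemma}\label{lem4.1}
There is a finite set $\mathcal Y$ of loops such that for all $v\in\ell^2(\Gam)$ and $|\te|\le\Theta$,
\[
\cE(v)\le C\max_{(y,n)\in\mathcal Y}\|\rho(\psi_n(y),t(y,n))v-v\|_2 .
\]
\end{lemma}
\begin{proof}
Let $H\subset\Gam\times\R$ be the group generated by the pairs $(\psi_n(y),t(y,n))$ of all loops. Let $H'$ be the closure of its image in $\Gab\times\R$. We show first that $H'$ is the whole group.

Take a periodic point $z=\wb\wb\cdots$ with $\wb$ of length $l$. Choose connecting words $\wa,\wa'$ so that $\wa\wb^k\wa'o$, with $n$ the length of $\wa\wb^k\wa'$, is a loop for every $k\ge1$. Since $r$ is H\"older, the difference in $\Gab\times\R$ between the pairs of the $(k+1)$th and the $k$th loops tends to the image of $(\psi_l(z),r_l(z))$. So $H'$ contains $([\gamma],\ell(\gamma))$ for all $\gamma$ outside $\Lambda'$.

If $\gamma\subset\Lambda'$, choose an orbit homoclinic to $\gamma$ which lies outside $\Lambda'$; homoclinic orbits are dense in $\Lambda$. The two orbits lie in a horseshoe, which has an injective coding. Let $\gamma_k$ be its closed orbit which winds $k$ times along $\gamma$ and then makes the homoclinic excursion once. For large $k$ it lies outside $\Lambda'$. The same computation shows that the difference between the pairs of $\gamma_{k+1}$ and $\gamma_k$ tends to $([\gamma],\ell(\gamma))$. By (A), $H'=\Gab\times\R$.

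A subgroup of a nilpotent group which maps onto the abelianization is the whole group. Hence $H$ projects onto $\Gam$, and so it contains $[H,H]=[\Gam,\Gam]\times\{0\}$. It follows that $H$ is dense in $\Gam\times\R$. In particular, it contains an element $(1,t_*)$ with $0<t_*\le1/\Theta$ and an element $(s,t_s)$ for each $s\in S$. We have
\begin{gather*}
|\te|\,\|v\|_2\le2t_*^{-1}\|\rho(1,t_*)v-v\|_2,\\
\|v*\one_s-v\|_2\le\|\rho(s,t_s)v-v\|_2+|t_s\te|\,\|v\|_2.
\end{gather*}
Express these finitely many elements as words in the generators of $H$ and apply the triangle inequality.
\end{proof}

\subsection{The energy inequality}
For $f:\Sigma\to\ell^2(\Gam)$ with $\|f\|_{(2)}<\infty$ set
\[
\Delta f(y)=\rho(\psi(y),r(y))f(y)-f(\sig y),\qquad w(f)=\|f-f(o)\|_\infty+\cE(f(o)).
\]
We can write $\cP f(x)=\sum_{\sig y=x}J(y)\frac12\big(\rho(\psi(y),r(y))f(y)+f(\sig y)\big)$. So Jensen's inequality, the parallelogram law and the invariance of $\mu$ give
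\begin{equation}\label{4.4}
\|\cP f\|_{L^2}^2\le\|f\|_{L^2}^2-\tfrac14\|\Delta f\|_{L^2}^2.
\end{equation}
The next lemma is a quantitative statement of Liv\v sic type. It says that the loss in (\ref{4.4}) controls the variation of $f$ both in $\Sigma$ and in $\Gam$.

\begin{lemma}\label{lem4.2}
For every $\ve>0$ there is $C_\ve$ such that $w(f)\le\ve|f|_\vt+C_\ve\|\Delta f\|_{L^2}$.
\end{lemma}
\begin{proof}
Write $v=f(o)$. By telescoping, for all $x$ and $n$,
\begin{equation}\label{4.5}
\|\rho(\psi_n(x),r_n(x))f(x)-f(\sig^nx)\|_2\le n\|\Delta f\|_\infty.
\end{equation}
Let $(y,n)\in\mathcal Y$, $k\ge1$ and $A=\rho(\psi_{kl_0}(o),r_{kl_0}(o))$. Apply (\ref{4.5}) to $o$ with $kl_0$ steps and to $\wc^ky$ with $kl_0+n$ steps. Since $\|f(\wc^ky)-v\|_2\le\vt^k|f|_\vt$, we get
\begin{gather*}
\|Av-v\|_2\le Ck\|\Delta f\|_\infty,\\
\|\rho(\psi_n(y),t_k(y,n))Av-v\|_2\le Ck\|\Delta f\|_\infty+\vt^k|f|_\vt.
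\end{gather*}
The first bound allows us to remove $A$ from the second. Replacing $t_k(y,n)$ by $t(y,n)$ costs at most $C\vt^k|\te|\,\|v\|_2\le C\vt^k\cE(v)$. By Lemma \ref{lem4.1}, for all large $k$,
\[
\cE(v)\le Ck\|\Delta f\|_\infty+C\vt^k|f|_\vt,
\]
where $C$ does not depend on $k$.

Next, for any $x\in\Sigma$ choose a connecting word $\wa$ of bounded length with $\wc^k\wa x\in\Sigma$. Applying (\ref{4.5}) to this point and using (\ref{4.1}), we have
\[
\|f(x)-v\|_2\le Ck\|\Delta f\|_\infty+\vt^k|f|_\vt+Ck\cE(v).
\]
Therefore
\begin{equation}\label{4.6}
w(f)\le Ck^2\|\Delta f\|_\infty+Ck\vt^k|f|_\vt.
\end{equation}

Finally, on a cylinder of length $j\ge2$ the oscillation of $\Delta f$ is at most $C\vt^j(|f|_\vt+|\te|\,\|f\|_\infty)$, and $|\te|\,\|f\|_\infty\le\Theta w(f)$. All cylinders have positive measure, and so
\[
\|\Delta f\|_\infty\le C_j\|\Delta f\|_{L^2}+C\vt^j(|f|_\vt+w(f)).
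\]
Insert this into (\ref{4.6}), and choose first $k$ and then $j$ large.
\end{proof}

\begin{proposition}\label{prop4.3}
There are $a_0,c>0$ such that $\cN(f)=\|f\|_{L^2}^2+a_0|f|_\vt^2$ satisfies
\begin{equation}\label{4.7}
\cN(\cP f)\le\cN(f)-c\big(|f|_\vt^2+w(f)^2\big).
\end{equation}
\end{proposition}
\begin{proof}
With $v=f(o)$ write
\[
\cL f(x)=\cL(f-v)(x)+v+\sum_{\sig y=x}J(y)\big(\rho(\psi(y),r(y))v-v\big).
\]
By (\ref{4.1}), the seminorm $|\cdot|_\vt$ of the last sum is at most $C\cE(v)$. So (\ref{4.3}) applied to $f-v$ gives $|\cL f|_\vt\le\vt|f|_\vt+Cw(f)$. By Lemma \ref{lem4.2} there is $\vt_1<1$ with $|\cP f|_\vt\le\vt_1|f|_\vt+C\|\Delta f\|_{L^2}$. By convexity of the square,
\[
|\cP f|_\vt^2\le\vt_1|f|_\vt^2+C_1\|\Delta f\|_{L^2}^2 .
\]
Multiply this by $a_0=1/(8C_1)$ and add (\ref{4.4}). We obtain
\[
\cN(f)-\cN(\cP f)\ge\tfrac18\|\Delta f\|^2_{L^2}+a_0(1-\vt_1)|f|^2_\vt,
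\]
and one more application of Lemma \ref{lem4.2} yields (\ref{4.7}).
\end{proof}

\begin{lemma}\label{lem4.4}
If $\|f\|_{(1)}\le1$, then for all $m\ge1$,
\[
\|\cP^mf\|_{(2)}^2+\sum_{j\ge m}w(\cP^jf)^2\le Cm^{-D/2}e^{-c\te^2m}.
\]
\end{lemma}
\begin{proof}
Put $\cN_m=\cN(\cP^mf)$, $v_m=\cP^mf(o)$ and $Q_m=|\cP^mf|_\vt^2+w(\cP^mf)^2$. Then $\|v_m\|_1\le1$, the numbers $\cN_m$ and $Q_m$ are bounded by (\ref{4.7}), and $\cN_m\le C(\|v_m\|_2^2+Q_m)$. The definition of $\cE$ gives $\te^2\cN_m\le CQ_m$, and (\ref{4.2}) gives $\cN_m\le CQ_m^{D/(D+2)}$. Hence, by (\ref{4.7}),
\[
\cN_m-\cN_{m+1}\ge c\max\big(\cN_m^{1+2/D},\ \te^2\cN_m\big).
\]
The first bound shows that $\cN_m^{-2/D}$ increases at each step at least by a constant. Use it up to time $m/2$ and use the second bound afterwards. This gives $\cN_m\le Cm^{-D/2}e^{-c\te^2m}$. It remains to note that $\sum_{j\ge m}Q_j\le C\cN_m$ by (\ref{4.7}), and that $\|\cdot\|_{(2)}^2\le C\cN(\cdot)$.
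\end{proof}

\subsection{Pointwise estimates}
For a locally constant $\vf$ put $u_m=\cP^m(\vf\one_1)$. In terms of the lazy chain,
\begin{equation}\label{4.8}
u_m(x)(g)=E_x\big(\vf(Y_m)e^{i\te R_m};\ \Psi_m=g\big).
\end{equation}
For a random walk one passes from $\ell^2$ to pointwise bounds by writing the kernel as a convolution. Here we write it as a convergent sum of convolutions.

\begin{proposition}\label{prop4.5}
For all $m\ge1$, $x,x'\in\Sigma$ and $g,g'\in\Gam$,
\begin{gather*}
|u_m(x)(g)|\le Cm^{-D/2}e^{-c\te^2m},\\
|u_m(x)(g)-u_m(x')(g')|\le C(1+|g^{-1}g'|)\,m^{-(D+1)/2}e^{-c\te^2m}.
\end{gather*}
\end{proposition}
\begin{proof}
We may assume that $m$ is large. Set $n=[m/4]$, $l=[n/4]$ and $\ve_m=m^{-D/4}e^{-c\te^2m}$ with a small $c$. For $n\le j<2n$ write $u_m=\cP^j\cP^nf_j$, where $f_j=u_{m-n-j}$. By Lemma \ref{lem4.4}, $\|f_j\|_{(2)}\le C\ve_m$. Approximating $f_j$ successively by functions which are constant on cylinders of length $1,2,\dots,l$, we get
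\[
f_j=\sum_{1\le|\wb|\le l}\one_{[\wb]}v_{j,\wb}+O(\vt^l),\qquad\|v_{j,\wb}\|_2\le C\vt^{|\wb|}\ve_m .
\]
Here $|\wb|$ is the length of the word, and the error is measured in $\|\cdot\|_\infty$. In the same norm $\cP^n$ differs by $O(e^{-cm})$ from the operator $\cQ=2^{-n}\sum_{i\ge l}\binom ni\cL^i$. Since $\cL$ commutes with convolution on the left,
\begin{equation}\label{4.9}
u_m(x)=\sum_{1\le|\wb|\le l}v_{j,\wb}*\cP^jk_\wb(x)+O(e^{-cm}),\qquad k_\wb=\cQ(\one_{[\wb]}\one_1).
\end{equation}

For $i=|\wb|$, the function $\cL^i(\one_{[\wb]}\one_1)$ takes at $x$ the value $J_i(\wb x)\rho(\psi_i(\wb x),r_i(\wb x))\one_1$ if $\wb x\in\Sigma$, and the value zero otherwise. By (\ref{2.9}) its $\|\cdot\|_{(1)}$ norm is at most $C\mu[\wb]$. Further powers of $\cL$ are uniformly bounded, and so $\|k_\wb\|_{(1)}\le C\mu[\wb]$. Now Lemma \ref{lem4.4} and the Cauchy--Schwarz inequality give
\begin{equation}\label{4.10}
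\|\cP^jk_\wb\|_\infty\le C\mu[\wb]\ve_m,\qquad\frac1n\sum_{n\le j<2n}w(\cP^jk_\wb)\le C\mu[\wb]\,m^{-1/2}\ve_m.
\end{equation}

We have $|v*v'(g)|\le\|v\|_2\|v'\|_2$ and $\sum_\wb\vt^{|\wb|}\mu[\wb]<\infty$. So (\ref{4.9}) and the first bound in (\ref{4.10}) give $|u_m(x)(g)|\le C\ve_m^2+Ce^{-cm}$.

Next, $(v*v')(g)=(v*v'*\one_{g^{-1}g'})(g')$. Therefore (\ref{4.9}) and (\ref{4.1}) yield
\[
|u_m(x)(g)-u_m(x')(g')|\le C(2+|g^{-1}g'|)\,\ve_m\sum_{\wb}\vt^{|\wb|}w(\cP^jk_\wb)+Ce^{-cm}.
\]
The left hand side does not depend on $j$, so we can average over $j$ and use the second bound in (\ref{4.10}). As $|\te|\le\Theta$, the terms $e^{-cm}$ are absorbed after decreasing the constant $c$ in the statement.
\end{proof}

\section{Local limit theorem: proof of Theorem \ref{thm2.4}}\label{sec5}

By linearity we may assume that $\vf\ge0$.

\subsection{Basic estimates}
Let first $\be$ be continuous and integrable, with a compactly supported Fourier transform. Choose $\Theta$ so that $[-\Theta,\Theta]$ contains this support. Fourier inversion, (\ref{4.8}) and Proposition \ref{prop4.5} give
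\begin{gather}
|K_m(x,g,T)|\le Cm^{-(D+1)/2},\label{5.1}\\
|K_m(x,g,T)-K_m(x',g',T')|\le Cm^{-(D+1)/2}\,\frac{1+|g^{-1}g'|+|T-T'|}{\sqrt m}.\label{5.2}
\end{gather}
Taking $\vf=1$ and such a $\be$ with $\be\ge\one_{[-1,1]}$, we obtain
\begin{equation}\label{5.3}
P_x(\Psi_m=g,\ |R_m-T|\le1)\le Cm^{-(D+1)/2}.
\end{equation}

\begin{lemma}\label{lem5.1}
For all $m\ge2$ and all $x,g,T$,
\[
P_x(\Psi_m=g,\ |R_m-T|\le1)\le Cm^{-(D+1)/2}\exp\Big(-c\,\frac{|g|+|T-m\bar r/2|}{\sqrt m}\Big).
\]
\end{lemma}
\begin{proof}
Split the trajectory at time $m_1=[m/2]$ and put $m_2=m-m_1$. Fix one point $x^a$ in each cylinder $[a]$ of length one. By (\ref{2.9}), we can restart the second part from the point $x^a$ with the same first symbol as $Y_{m_1}$. This changes probabilities by a bounded factor and the increment of $R$ by a bounded amount, and it leaves the increment of $\Psi$ unchanged. Hence the probability in question is at most
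\[
C\sum_a(P_x\otimes P_{x^a})\big(\Psi'_{m_2}\Psi_{m_1}=g,\ |R'_{m_2}+R_{m_1}-T|\le C\big),
\]
where primes refer to the second, independent, chain. On this event one of $\mathsf d_{m_1}$ and $\mathsf d'_{m_2}$ is at least $\frac12(|g|+|T-m\bar r/2|)-C$. Condition on that chain, apply (\ref{5.3}) to the other one, and then use Lemma \ref{lem3.3}.
\end{proof}

\subsection{Local limit theorem for the lazy chain}

\begin{lemma}\label{lem5.2}
The measure $\lambda$ from (\ref{3.4}) has a continuous density $q$ with $q(z,\tau)\le Ce^{-c(\|z\|+|\tau|)}$. Let $\be$ be compactly supported and Riemann integrable. Then
\[
m^{(D+1)/2}K_m(x,g,m\bar r/2+\tau\sqrt m)-q(\del_{1/\sqrt m}\hat g,\tau)\int\vf\,d\mu\int\be\,du\to0
\]
as $m\to\infty$, uniformly in $x\in\Sigma$ and for bounded $|g|/\sqrt m$ and $\tau$.
\end{lemma}
\begin{proof}
Let first $\be$ be as in (\ref{5.1}), and set
\[
k_m(x,g,\tau)=m^{(D+1)/2}K_m(x,g,m\bar r/2+\tau\sqrt m).
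\]
These functions are uniformly bounded. Suppose that $(\del_{1/\sqrt m}\hat g_m,\tau_m)$ and $(\del_{1/\sqrt m}\hat g'_m,\tau'_m)$ have the same limit. Then $|g_m^{-1}g'_m|=o(\sqrt m)$, and (\ref{5.2}) shows that $k_m(x_m,g_m,\tau_m)-k_m(x'_m,g'_m,\tau'_m)\to0$ for arbitrary $x_m,x_m'$. The sets $\del_{1/\sqrt m}\hat\Gam$ become dense. By the Arzel\`a--Ascoli argument, every subsequence therefore contains a further one along which
\[
k_m(x,g,\tau)-k(\del_{1/\sqrt m}\hat g,\tau)\to0
\]
for some continuous $k$, with the uniformity stated in the lemma.

To identify $k$, take $F\in C_c(\fg\times\R)$. A change of variables gives
\begin{multline*}
m^{-D/2}\sum_g\iint k_m(x,g,\tau)F(\del_{1/\sqrt m}\hat g,\tau)\,d\tau\,d\mu(x)\\
=\int\be(u)\,E_\mu\Big(\vf(Y_m)F\Big(\del_{1/\sqrt m}\hat\Psi_m,\frac{R_m-u-m\bar r/2}{\sqrt m}\Big)\Big)du .
\end{multline*}
By (\ref{2.2}) and (\ref{3.4}), in the limit this becomes $\iint kF\,dz\,d\tau=\int\vf\,d\mu\int\be\,du\int F\,d\lambda$. Taking $\vf=1$ and $\int\be\,du=1$, we see that $\lambda$ has a continuous density $q$. In general $k=q\int\vf\,d\mu\int\be\,du$, so the whole sequence converges.

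A compactly supported Riemann integrable $\be$ lies between two functions of the type just considered whose integrals are arbitrarily close. Indeed, one can use step functions and then the Beurling--Selberg majorants and minorants of intervals. Since $K_m$ is monotone in $\be$, the convergence extends to such $\be$. The bound on $q$ now follows from Lemma \ref{lem5.1}.
\end{proof}

\subsection{Completing the proof of Theorem \ref{thm2.4}}
By Lemma \ref{lem5.2}, the density $p_{\bar r/2}(z)=\int q(z,\tau)d\tau$ exists, is continuous and is at most $Ce^{-c\|z\|}$. By scaling the same is true for every $p_t$. The $V_1$ marginal of $p_t$ is Gaussian and has a density, and so $\vs+\vs^\top$ is nondegenerate.

Any two points of $G_\infty$ are joined by a path tangent to the span of $X_1,\dots,X_b$, and such a path can be traversed in an arbitrarily short time. By the Stroock--Varadhan support theorem $p_t$ has full support, so the set $\{p_{1/2}>0\}$ is open and dense. In the convolution $p_1=p_{1/2}*p_{1/2}$ on $G_\infty$, the integrand is thus positive on the intersection of two open dense sets. Hence $p_1>0$ everywhere.

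Now we sum in (\ref{3.3}). Set $m_T=2T/\bar r$. For large $T$ only the terms with $m\ge cT$ are nonzero, and by Lemma \ref{lem5.1},
\[
|K_m(x,g,T)|\le Cm^{-(D+1)/2}\exp\big(-c(|g|+|m-m_T|)/\sqrt m\big).
\]
For any $A\ge0$, the terms with $m\le2m_T$ and $|m-m_T|\ge A\sqrt T$ contribute at most $CT^{-D/2}e^{-cA}e^{-c|g|/\sqrt T}$. For $m>2m_T$ we have $(|g|+|m-m_T|)/\sqrt m\ge c(\sqrt{|g|}+\sqrt m)$, so these terms contribute at most $Ce^{-c\sqrt T-c\sqrt{|g|}}$. Taking $A=0$ proves (\ref{2.11}).

In view of (\ref{2.11}) and the decay of $p_1$, it suffices to prove (\ref{2.10}) for bounded $|g|/\sqrt T$. Apply Lemma \ref{lem5.2} to the terms with $|m-m_T|<A\sqrt T$. The corresponding points $\tau=(T-m\bar r/2)/\sqrt m$ have spacing $(1+o(1))\bar r/(2\sqrt{m_T})$, so these terms form a Riemann sum. Letting $T\to\infty$ and then $A\to\infty$, we obtain
\[
U(x,g,T)=\frac{m_T^{-D/2}}{\bar r}\,p_{\bar r/2}(\del_{1/\sqrt{m_T}}\hat g)\int\vf\,d\mu\int\be\,du+o(T^{-D/2}).
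\]
By scaling this is (\ref{2.10}). \qed

\section{Mixing and closed orbits}\label{sec6}

\subsection{Proof of Theorem \ref{thm2.3}}
The pullback of $f_i$ to $\Sigma^\pm\times\Gam\times\R$ is continuous, invariant under the map (\ref{2.7}) and compactly supported modulo this map. Using a partition of unity, write it as $\sum_{n\in\Z}F_i\circ\mathsf S^n$ with $F_i$ continuous and compactly supported. Then $\int f_id\tilde\fm=\bar r^{-1}\sum_{g'}\iint F_i(y,g',u)\,d\mu\,du$. For large $T$ the left hand side of (\ref{2.6}) equals
\begin{equation}\label{6.1}
\frac1{\bar r}\sum_{n\ge0}\sum_{g'}\iint F_1(y,g',u)\,F_2\big(\sig^ny,\ g^{-1}g'\psi_n(y),\ u+T-r_n(y)\big)\,d\mu\,du .
\end{equation}
We prove the required asymptotics of (\ref{6.1}) for all compactly supported continuous $F_1,F_2$.

Suppose first that $F_i(y,g',u)=\vf_i(y)\one_{g_i}(g')\be_i(u)$, where $\vf_i$ is locally constant on $\Sigma$. Then (\ref{6.1}) equals
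\[
\bar r^{-1}\int\vf_2(x)\,U(x,g_1^{-1}gg_2,T)\,d\mu(x),
\]
where $U$ is built from $\vf_1$ and $\be(t)=\int\be_1(u)\be_2(u-t)du$. Since $p_1$ is continuous and vanishes at infinity, $p_T(\hat g_1^{-1}\hat g\hat g_2)=p_T(\hat g)+o(T^{-D/2})$ uniformly in $g$. So the claim follows from (\ref{2.10}).

The claim passes to uniform limits with supports in a fixed compact set, because the errors are dominated by small multiples of a fixed nonnegative sum of such products. Hence it holds when the $F_i$ depend only on the coordinates $y_n$ with $n\ge0$. If they depend only on the coordinates with $n\ge-j$, replace them by $F_i\circ\mathsf S^j$. This changes neither their integrals nor, for large $T$, the sum (\ref{6.1}). A final uniform approximation completes the proof. \qed

\subsection{Conjugacy classes}
We will use the following consequence of the theorem of Comte, Lion and Rolin \cite{CLR}. Let $\{B_a\}_{a>1}$ be a semialgebraic family of subsets of $\R^n$ of finite volume. Then the volume of $B_a$ is a polynomial in globally subanalytic functions of $a$ and their logarithms. These functions have convergent Puiseux expansions at infinity. So the volume either vanishes for large $a$ or is asymptotic to $ca^d(\log a)^k$, with $c>0$, a rational $d$ and an integer $k\ge0$.

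\begin{lemma}\label{lem6.1}
Let $\al$ be a conjugacy class. There are a rational $d\ge0$, an integer $k\ge0$ and a nonzero Radon measure $\lambda_\al$ on $\fg$ such that, with $v(a)=a^d(\log a)^k$,
\[
\lim_{a\to\infty}\frac1{v(a)}\sum_{g\in\al}F(\del_{1/a}\hat g)=\int F\,d\lambda_\al\quad\text{for }F\in C_c(\fg).
\]
In particular, $\#\{g\in\al:|g|\le a\}\asymp v(a)$ as $a\to\infty$.
\end{lemma}
\begin{proof}
Fix $g_0\in\al$ and let $Z$ be the centralizer of $\hat g_0$ in $G$. It is a connected rational subgroup, and so $Z\cap\hat\Gam$ is a cocompact lattice in $Z$. Let $\nu$ be the image of an invariant measure on $G/Z$ under $u\mapsto u\hat g_0u^{-1}$. The map $g\mapsto\hat g$ sends $\al$ onto a conjugacy class of $\hat\Gam$, and its fibers have the same finite size. If $B$ is a bounded fundamental domain for $G/\hat\Gam$, unfolding gives, after normalizing $\nu$,
\begin{equation}\label{6.2}
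\frac1{\mathrm{vol}(B)}\int_B\sum_{g\in\al}F(u\hat gu^{-1})\,du=\int F\,d\nu .
\end{equation}
In particular, $\nu$ is finite on compact sets.

In Malcev coordinates on $G/Z$ the invariant measure is the Lebesgue measure and the map $u\mapsto u\hat g_0u^{-1}$ is polynomial (see \cite{CG}). So for every bounded semialgebraic $Q\subset\fg$, the number $\nu(\del_aQ)$ is the volume of a semialgebraic family. For $Q_0=\{\|z\|\le1\}$ it is nondecreasing and eventually positive. We define $d$ and $k$ by $\nu(\del_aQ_0)\sim cv(a)$.

Any box $Q$ lies in some $\del_AQ_0$, and so $\nu(\del_aQ)/v(a)$ is bounded. By the form of its asymptotics it converges. Approximating by step functions, we see that $v(a)^{-1}\int F\circ\del_{1/a}\,d\nu$ converges for all $F\in C_c(\fg)$. The limit is a Radon measure $\lambda_\al$ with $\lambda_\al(Q_0)\ge c$.

Finally, the linear maps $z\mapsto\del_{1/a}(u\cdot\del_az\cdot u^{-1})$ tend to the identity as $a\to\infty$, uniformly in $u\in B$. Apply (\ref{6.2}) to $F\circ\del_{1/a}$. Taking $F\ge0$ equal to $1$ near $\del_AQ_0$, we see that the number of $g\in\al$ with $\|\hat g\|\le Aa$ is $O(v(a))$ for each $A$. For a general $F$, uniform continuity then shows that the conjugation by $u$ can be removed with an error $o(v(a))$. The last claim follows from (\ref{2.1}) and the regular variation of $v$.
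\end{proof}

Write $P_\al(T)=\sum_{g\in\al}p_T(\hat g)$. Summing over dyadic shells, we obtain from Lemma \ref{lem6.1} that
\begin{equation}\label{6.3}
\lim_{A\to\infty}\limsup_{T\to\infty}\frac1{v(\sqrt T)}\sum_{g\in\al,\ |g|>A\sqrt T}\exp\big(-c(|g|/\sqrt T)^{1/2}\big)=0.
\end{equation}
So the lemma applies also to $F=p_1$, and
\begin{equation}\label{6.4}
P_\al(T)\sim T^{-D/2}v(\sqrt T)\int p_1\,d\lambda_\al.
\end{equation}
The integral is finite, and it is positive because $p_1>0$.

\subsection{Proof of Theorem \ref{thm2.1}}
Let $\mu$ correspond to $\fm_*$. Then (\ref{2.8}) holds and $\log J$ is cohomologous to $\om_*\circ\psi-hr$. So a point $z=\sig^nz$ which codes $\gamma$ has the weight
\[
J_n(z)=e^{\om_*(\langle\gamma\rangle)-h\ell(\gamma)}.
\]
Fix $\be(u)=e^{hu}\one_{(-1,0]}(u)$ and set
\[
\mathcal Z(g,T)=\sum_{n\ge1}\ \sum_{\sig^nz=z,\ \psi_n(z)=g}J_n(z)\be(r_n(z)-T).
\]
Only $n\asymp T$ contribute to this sum.

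Fix $j\ge1$ and a point $x^\wb$ in each cylinder $[\wb]$ of length $j$. For $n\ge j$, the map $z\mapsto y=z_0\cdots z_{n-1}x^\wb$ is a bijection from the fixed points of $\sig^n$ in $[\wb]$ onto $[\wb]\cap\sig^{-n}x^\wb$. By (\ref{2.9}) it preserves $\psi_n$ and changes $\log J_n$ and $r_n$ by at most $C\vt^j$.

Apply Theorem \ref{thm2.4} with $x=x^\wb$ and $\vf=\one_{[\wb]}$, replacing $\be$ by its supremum and by its infimum over $C\vt^j$-neighborhoods. Sum over $\wb$, using $\sum_\wb\mu[\wb]=1$. Letting $T\to\infty$ and then $j\to\infty$, we get, uniformly in $g$,
\[
\mathcal Z(g,T)=\bar r^{-1}p_T(\hat g)\int\be\,du+o(T^{-D/2}).
\]
The same comparison with $j=1$ shows that $\mathcal Z$ satisfies the bound (\ref{2.11}). By Lemma \ref{lem6.1}, (\ref{6.3}) and (\ref{6.4}), we can sum over the class:
\begin{equation}\label{6.5}
\sum_{g\in\al}\mathcal Z(g,T)\sim\bar r^{-1}P_\al(T)\int\be\,du.
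\end{equation}

The right hand side of (\ref{6.5}) decays at most polynomially, so we may discard any family of orbits whose total weight is $O(e^{-cT})$. We discard three families, estimating each without any restriction on the class.

First, the pressure of $\log J+t(r-\bar r)$ is $O(t^2)$. Hence $\sum_{\sig^nz=z}J_n(z)e^{t(r_n(z)-n\bar r)}\le Ce^{Ct^2n}$ for small $|t|$. By the Chebyshev inequality, for every $\ve>0$ the points with $|n\bar r-T|>\ve T$ have exponentially small total weight.

Second, $\sum_{\sig^lz=z}J_l(z)\le C$ and $J_l\le Ce^{-cl}$ for all $l$. Writing $J_n=J_l\cdot J_{n-l}\circ\sig^l$, we see that the points of least period $l\le n/2$ have exponentially small total weight.

Third, consider the orbits in $\Lambda'$ and the symbolic orbits over $\Lambda'$. The potential $F_{\om_*}-h$ has pressure zero, and its unique equilibrium state has full support. By expansiveness its pressure on a closed invariant subset is attained, so on a proper one it is negative. This holds in $\Lambda$ and in the suspension. Hence these orbits also have exponentially small total weight.

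Each remaining prime closed orbit with class $\al$ and period in $(T-1,T]$ is counted in (\ref{6.5}) exactly $n$ times, where $|n\bar r-T|\le\ve T$. Each time it contributes $e^{\om_*(\al)-hT}$. As $\ve$ is arbitrary and $\int\be\,du=(1-e^{-h})/h$, we conclude that
\[
\pi(T,\al)-\pi(T-1,\al)\sim(1-e^{-h})\,e^{-\om_*(\al)}\,\frac{e^{hT}}{hT}\,P_\al(T).
\]
By (\ref{6.4}) the function $P_\al(T)/T$ is regularly varying. Summing the last relation over $T,T-1,T-2,\dots$ therefore gives (\ref{2.4}). Together with (\ref{6.4}) and Lemma \ref{lem6.1} this yields (\ref{2.5}), with $d_\al=d$ and $k_\al=k$. \qed

\end{document}
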